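\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand\mc{\mathcal}
\newcommand\E{\mathbb{E}}
\newcommand\one{\mathbf{1}}
\newcommand\late{\mathrm{late}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Beyond the square-root barrier for nearly perfect\\ matchings in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 1ex
\maketitle

\begin{abstract}
Fix $r\ge3$ and consider an $r$-uniform, $D$-regular hypergraph in which no pair
of vertices has degree more than $L$. We prove that some matching saturates all
but a proportion $(L/D)^{\frac{r-1}{r(r-2)}-o(1)}$ of the vertices. For linear
triple systems this replaces the bound $D^{-1/2+o(1)}$ of Alon, Kim and Spencer
by $D^{-2/3+o(1)}$, and so settles the remaining case of their question of
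whether their bound is tight. The main tool is a weighted random greedy process
whose vertex degrees are self-correcting. The same process removes the term
$\sqrt{L/D}$ from the best known bound in terms of the degrees of sets of all
sizes.
\end{abstract}

\section{Introduction}

Fix an integer $r\ge3$. Let $\mc H$ be an $r$-uniform hypergraph with $N$
vertices, each of degree $D$, and let $L$ be the largest degree of a pair of
vertices. We call $\mc H$ \emph{linear} if $L=1$. Write $\lambda(\mc H)$ for the
proportion of vertices that a maximum matching leaves unsaturated. A theorem of
Frankl and R\"odl \cite{fr} and Pippenger (see \cite{ps}), which grew out of the
R\"odl nibble \cite{rodl}, states that $\lambda(\mc H)\to0$ as $L/D\to0$. Our
subject is the rate of convergence.

For linear hypergraphs, Alon, Kim and Spencer \cite{aks} proved in 1997 that
\begin{equation}\label{eq:aks}
\lambda(\mc H)=O\big(D^{-1/2}\log^{3/2}D\big)\ \text{ if } r=3,
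\qquad
\lambda(\mc H)=O\big(D^{-1/(r-1)}\big)\ \text{ if } r\ge4,
\end{equation}
and they asked whether this is tight. Kang, K\"uhn, Methuku and Osthus
\cite{kkmo} showed that it is not when $r\ge4$. Their method gives no gain when
$r=3$, and to our knowledge the exponent $1/2$ has not been improved.

A simple heuristic explains (\ref{eq:aks}) and suggests how to do better. Suppose
that a matching is being built at random, and that the unsaturated vertices look
like a random set of density $\rho$. Each of them then lies in about
$D\rho^{r-1}$ available edges, so the supply runs out at $\rho=D^{-1/(r-1)}$. But
we can also enlarge the matching by trading $t$ of its edges for $(r-1)t+1$ new
ones, arranged in a tree. Such a trade uses $r(r-2)t+r$ unsaturated vertices, so
the number of trades available at a vertex should be of order
\[ D^{(r-1)t+1}\rho^{\,r(r-2)t+r-1}. \]
This supply lasts until $\rho=D^{-\theta_t}$, where
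\begin{equation}\label{eq:theta}
\theta_t=\frac{(r-1)t+1}{r(r-2)t+r-1},
\qquad\text{which increases with $t$ to}\qquad
\theta=\frac{r-1}{r(r-2)} .
\end{equation}
We show that the limiting exponent is achieved in every hypergraph.

\begin{theorem}\label{thm:main}
For every $r\ge3$ and $\varepsilon>0$ there is a constant $C$ such that every
$r$-uniform, $D$-regular hypergraph $\mc H$ with pair degrees at most $L\le D$
satisfies
\[ \lambda(\mc H)\le C\left(\frac LD\right)^{\frac{r-1}{r(r-2)}-\varepsilon}. \]
In particular, every linear $3$-uniform, $D$-regular hypergraph satisfies
$\lambda(\mc H)\le D^{-2/3+o(1)}$.
\end{theorem}

\noindent
No relation between $D$ and $N$ is assumed. We deduce Theorem~\ref{thm:main} from
a general result on a random greedy process (Theorem~\ref{thm:process} below),
which also has the following consequence.

\begin{theorem}\label{thm:codegrees}
Let $r\ge2$ and let $\mc H$ be $r$-uniform and $D$-regular. Let $D_j$ be the
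largest degree of a set of $j$ vertices, and suppose that
\[ \rho:=\max_{2\le j\le r}\,(D_j/D)^{1/(j-1)}\le 1/2 . \]
Then $\lambda(\mc H)=O(\rho\log(1/\rho))$, with a constant depending only on $r$.
\end{theorem}

\noindent
As a function of $\rho$ this is sharp up to the logarithm: take the complete
$r$-uniform hypergraph on a number of vertices not divisible by $r$.

Kostochka and R\"odl \cite{kr} and Vu \cite{vu} extended (\ref{eq:aks}) to
general $L$, obtaining $(L/D)^{1/(r-1)-o(1)}$. The improvement in \cite{kkmo}
adds to the exponent $1/(r-1)$ any number smaller than
$\frac{r-3}{(r-1)(r^3-2r^2-r+4)}$. Theorem~\ref{thm:main} adds any number smaller
than $\frac1{r(r-1)(r-2)}$, which is more for every $r\ge3$. Gould and Kelly
\cite{gk}, strengthening \cite{vu}, proved a bound like that of
Theorem~\ref{thm:codegrees} (together with pseudorandomness properties that we do
not consider), but with $\rho$ replaced by $\max\{\rho,\sqrt{L/D}\}$. Far
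stronger results are known for Latin squares and Steiner triple systems
\cite{kpsy,mont}, where one can exploit the fact that $N=O(D)$.

The term $\sqrt{L/D}$ is the main obstacle. Bennett and Bohman \cite{bb} isolated
its source when they analyzed random greedy matching by the critical interval
method of Bohman, Frieze and Lubetzky \cite{bfl}. In their analysis the number of
remaining edges is self-correcting, but the vertex degrees pick up variations of
order $\sqrt{LD}$ early on and may never lose them. They observed that further
progress calls for self-correction of the degrees. (See \cite{bfl2,keevash} for
later work on the end of that process.) A nibble can absorb these variations by
discarding vertices, at a cost of about $\sqrt{L/D}$. When $r=3$ this cost is
already as large as (\ref{eq:aks}), so augmenting trees alone gain nothing.

We follow the lead of \cite{bb} by building the self-correction into the process.
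The edges carry weights, and after each greedy step we adjust the weights so that
every weighted degree returns to one. The linear system that we have to solve may
be arbitrarily ill-conditioned. Nevertheless, the expected cost of the adjustment
is governed by the \emph{squares} of the variations, and is of order $L/D$.

Several ingredients come from earlier work. The trees with $t=1$ are the
augmenting stars of \cite{kkmo}. Weighted versions of the nibble go back to Kahn
\cite{kahn}, and rescaling weights so that they form exact martingales is the
device used by Blikstad, Svensson, Vintan and Wajc \cite{bsvw} for online
matching. Moving only in directions that preserve linear constraints is a
standard idea in discrepancy theory \cite{bf,bansal,lm}.

We do not determine the best possible exponent. Steiner triple systems whose
order is not divisible by $3$ show that $\lambda(\mc H)$ can be of order $1/D$,
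and the natural guess is that this is close to the worst case.

\begin{conjecture}
Every linear $3$-uniform, $D$-regular hypergraph $\mc H$ satisfies
$\lambda(\mc H)\le D^{-1+o(1)}$.
\end{conjecture}

Section~\ref{sec:dyn} defines the process, states our result about it and deduces
Theorem~\ref{thm:codegrees}. That result is proved in Section~\ref{sec:proof}. In
Section~\ref{sec:trees} we apply it to a hypergraph of augmenting trees and obtain
Theorem~\ref{thm:main}.

\section{Dynamic Concentration}\label{sec:dyn}

In this section and the next, $\mc G$ is a hypergraph on a set $W$ of at most $N$
vertices. Its edges are nonempty, have size at most $K$, and may be repeated.
Implied constants depend only on $K$. Given weights $x_\sigma$ on the edges and a
set $S\subseteq W$, we write $x(S)=\sum_{\sigma\supseteq S}x_\sigma$, and we
abbreviate $x(\{v\})$ and $x(\{u,v\})$ to $x(v)$ and $x(uv)$.

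Let $x^0$ be a fractional matching of $\mc G$, so that $x^0\ge0$ and
$x^0(v)\le1$ for all $v$. Each vertex is labeled \emph{tight} or \emph{loose},
and each edge is labeled \emph{early} or \emph{late}. We fix $0<s,\rho\le1/2$ and
make the following assumption.
\begin{itemize}
\item[(A)] The early edges at a tight vertex have total weight at most $1-s$. The
edges at a loose vertex have total weight at most $1-s$.
\end{itemize}
Let $x^0_{\late}$ be the restriction of $x^0$ to the late edges, let $\ell(S)$ be
the number of tight vertices in $S$, and define
\[
T=2\log(1/\rho),\qquad
\Theta=\sum_{S\subseteq W,\ |S|\ge2}s^{-|S|}
\Big(x^0(S)^2+\rho^{2-\ell(S)}x^0_{\late}(S)^2\Big).
\]

The process has two phases of $n$ steps each, where $n$ is very large. Put
$\delta=T/(2n)$. The early edges are \emph{active} in the first phase and the late
edges are active in the second. Loose vertices are \emph{guarded} in both phases,
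and tight vertices only in the first.

We maintain a matching $\mc M$, and weights $x_\sigma$ on edges that avoid the
vertices saturated by $\mc M$. Each unsaturated vertex $v$ also has a \emph{loop}
$\{v\}$, which is not counted as an edge and is never active. Loops have
nonnegative weights, and at the start of each step the edges and the loop at an
unsaturated vertex have total weight exactly one. Each edge has a
\emph{trajectory} $y_\sigma$, and each vertex has an \emph{exposure} $H_v$.
Initially $\mc M=\emptyset$, $x_\sigma=y_\sigma=x^0_\sigma$ and $H_v=0$. To
\emph{delete} an edge is to add its weight to the loop at each of its vertices
and then set $x_\sigma=y_\sigma=0$. Edges of weight zero are always deleted.

On real functions of the edges and loops of positive weight we use the inner
product $\langle f,f'\rangle=\sum_\sigma x_\sigma f_\sigma f'_\sigma$. On
functions of the unsaturated vertices we use the standard inner product. Define
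\[ (Bf)_v=\sum_{\sigma\ni v}x_\sigma f_\sigma ,\qquad\text{so that}\qquad
(B^*a)_\sigma=\sum_{v\in\sigma}a_v , \]
and let $\Pi$ be the orthogonal projection onto $(\ker B)^\perp$. Let $\Gamma(S)$
be the total weight of the active edges that meet $S$. Let $\iota_\sigma$ be $1$
if $\sigma$ is active and $0$ otherwise. A step has four parts.

\begin{enumerate}
\item \emph{Choose.} Select at most one active edge, choosing $\tau$ with
probability $\delta x_\tau$, and add it to $\mc M$. With the remaining probability
$\pi=1-\delta\Gamma(W)$ the step is \emph{idle}. For each edge or loop $\sigma$
put
\[
z_\sigma=\begin{cases}
-\one[\sigma\cap\tau\ne\emptyset]+\one[\sigma=\tau]/x_\tau
   &\text{if $\tau$ is chosen},\\
\delta\,(\Gamma(\sigma)-\iota_\sigma)/\pi&\text{if the step is idle}.
\end{cases}
\]
In both cases add $\delta\Gamma(\{v\})$ to each $H_v$.

\item \emph{Correct.} Let $g=\Pi z$. If $\tau$ was chosen, set the weights and
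trajectories of all edges and loops that meet it to zero. For all others, multiply
$x_\sigma$ by $(1+z_\sigma)(1-g_\sigma)$ and $y_\sigma$ by $1+z_\sigma$.

\item \emph{Repair.} Move each edge weight to the nearest point of
$[0,2y_\sigma]$, and each loop weight to the nearest point of $[0,\infty)$. Then,
at each vertex in turn where the total weight exceeds one, scale the weights down
so that it equals one. Finally raise the loops so that the total at every
unsaturated vertex is one.

\item \emph{Prune.} Delete
(a) all edges containing a pair with $x(uv)>1/T$,
(b) all edges containing a guarded vertex with $H_v\ge\log(8/s)$, and
(c) in the last step of a phase, all active edges.
\end{enumerate}
Rule (a) is also applied once before the first step.

\begin{theorem}\label{thm:process}
Assume {\rm(A)}. If $n$ is sufficiently large, then the final matching satisfies
\[ \sum_{\sigma\in\mc G}\big|\Pr(\sigma\in\mc M)-x^0_\sigma\big|
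=O\big(\rho N+s^{-2}\,T\,\Theta\big). \]
\end{theorem}

To obtain Theorem~\ref{thm:codegrees}, take $\mc G=\mc H$, $x^0_\sigma=1/D$ and
$s=1/2$, with all vertices tight and all edges late. Then
$x^0(S)\le\rho^{|S|-1}$ and $\sum_Sx^0(S)\le2^rN$, so $\Theta=O(\rho N)$. Hence
the expected number of unsaturated vertices is $O(\rho N\log(1/\rho))$.

\section{Proof}\label{sec:proof}

We first outline the argument. The multiplier $1+z$ is what one would use if
distinct vertices behaved independently, and the trajectories $y_\sigma$ record
its cumulative effect. It has mean one, but it disturbs the weighted degrees near
the chosen edge. Subtracting $g$ removes the disturbance exactly. Indeed, the
vector
\[ x^*_\sigma=x_\sigma(1+z_\sigma-g_\sigma) \]
has total weight one at every vertex that was unsaturated before the step, because
$B(z-g)=0$. Also $\E z=0$ and hence $\E g=0$, so that $\E x^*=x$. If we could
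always pass to $x^*$ then nothing would be lost. We cannot, since $x^*$ may have
negative entries and may put weight on edges that meet $\tau$.

We show that the cost of staying close to $x^*$ is controlled by
\[ \Phi=\sum_{u\ne v}x(uv)^2 , \]
where the sum is over ordered pairs. We bound $\Phi$ by means of the trajectories,
which is possible because $x_\sigma\le2y_\sigma$. In the spirit of \cite{bfl,bb},
we regard $[y_\sigma,2y_\sigma]$ as a critical interval for $x_\sigma$ and pay
attention to $x_\sigma$ only while it lies in this interval. As $N$ may be
arbitrarily large, some weights will cross their intervals. So we do not take a
union bound, but bound the expected total weight that crosses.

Asymptotic notation of the form $o(\cdot)$ refers to $n\to\infty$ with everything
else fixed, uniformly over steps and outcomes. Thus errors of size $o(\delta)$ per
step add up to $o(1)$. Expectations in statements about one step are conditional
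on the past. The following lemma is used here and again in
Section~\ref{sec:trees}. Let $A$ be the matrix with entries $x(uv)$ off the
diagonal and zeros on it.

\begin{lemma}\label{lem:alg}
Suppose that the total weight at each vertex is one, and let $Z=\Pi-B^*B$. Then
$\|A\|\le K$, $\|B\|^2\le K$, $\|Z\|\le K$, and
\[ \tr Z^2\le\Phi,\qquad \Pi=B^*(I-A)B+Z^2 . \]
\end{lemma}

\begin{proof}
We have $BB^*=I+A$, and the rows of $A$ sum to at most $K-1$. The self-adjoint
operator $Z$ vanishes on $\ker B$. On $(\ker B)^\perp$ its eigenvalues are
$1-\alpha$, where $\alpha$ runs over the nonzero eigenvalues of $I+A$. This gives
the norm bounds and $\tr Z^2\le\tr A^2=\Phi$. Finally,
$Z^2=\Pi-2B^*B+B^*(I+A)B$.
\end{proof}

\subsection{The correction}

If $\tau$ is chosen, put
$\nu_\sigma=x_\sigma\one[\sigma\cap\tau\ne\emptyset]+\one[\sigma=\tau]$. In an
idle step put $\nu_\sigma=x_\sigma|z_\sigma|$. Define the \emph{error} of the step
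to be
\[ \mc E=\sum_\sigma\nu_\sigma|g_\sigma| . \]
Since $x_\sigma|z_\sigma|\le\nu_\sigma$ in both cases,
\begin{equation}\label{eq:g}
\|g\|^2=\langle z,g\rangle\le\mc E .
\end{equation}

\begin{lemma}\label{lem:key}
In each step, $\E\,\mc E=O(\delta\Phi)+o(\delta)$.
\end{lemma}

\begin{proof}
In an idle step $z_\sigma=O(\delta)$ for all $\sigma$, so
$\mc E\le\|z\|\,\|g\|\le\|z\|^2=o(\delta)$.

Suppose that $\tau$ is chosen, and let $\beta=-Bz$. Then $\beta_v=0$ for
$v\in\tau$. For $v\notin\tau$, the number $\beta_v$ is the weight of the edges at
$v$ that meet $\tau$. Hence $0\le\beta\le A\one_\tau$ entrywise. By
Lemma~\ref{lem:alg},
\[ g=-B^*(I-A)\beta+Z^2z . \]
We bound the contributions of these two terms separately.

The sum $\sum_{\sigma\ni v}\nu_\sigma$ equals $2$ for $v\in\tau$ and $\beta_v$
otherwise. So the first term contributes to $\mc E$ at most
\[
\langle2\cdot\one_\tau+\beta,\ \beta+A\beta\rangle
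=\|\beta\|^2+2\langle A\one_\tau,\beta\rangle+\langle\beta,A\beta\rangle
\le(K+3)\|A\one_\tau\|^2 .
\]
By the Cauchy--Schwarz inequality,
\[ \sum_\tau x_\tau\|A\one_\tau\|^2
\le K\sum_\tau x_\tau\sum_{u\in\tau}\sum_{v\ne u}x(uv)^2\le K\Phi . \]

For the second term write
$(Z^2f)_\sigma=\sum_{\sigma'}\kappa(\sigma,\sigma')x_{\sigma'}f_{\sigma'}$. The
matrix $\kappa$ is positive semidefinite, so
$2|\kappa(\sigma,\sigma')|\le\kappa(\sigma,\sigma)+\kappa(\sigma',\sigma')$.
Moreover $\sum_\sigma x_\sigma\kappa(\sigma,\sigma)=\tr Z^2\le\Phi$. As
$\sum_\sigma\nu_\sigma\le K+1$, the second term contributes at most
\[ \sum_{\sigma,\sigma'}\nu_\sigma\nu_{\sigma'}|\kappa(\sigma,\sigma')|
\le(K+1)\sum_\sigma\nu_\sigma\kappa(\sigma,\sigma). \]
For fixed $\sigma$, the sum of $x_\tau\nu_\sigma$ over all active $\tau$ is at
most $(K+1)x_\sigma$. So multiplying the last display by $x_\tau$ and summing over
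$\tau$ gives at most $(K+1)^2\Phi$. Since $\tau$ is chosen with probability
$\delta x_\tau$, the lemma follows.
\end{proof}

\subsection{Degrees of pairs}

In the next lemma we regard pruning as a separate move, so that a stopping time
may fall just before it or just after it.

\begin{lemma}\label{lem:pairs}
For each pair $u\ne v$ let $i_{uv}$ be a stopping time. Then
\[ \sum_{u\ne v}\E\big[x(uv)^2\text{ at time }i_{uv}\big]=O(\Theta). \]
\end{lemma}

\begin{proof}
Fix edges $\sigma$ and $\sigma'$, possibly equal, and let $S=\sigma\cap\sigma'$.
Parts 1 and 2 of a step multiply $y_\sigma y_{\sigma'}$ by a factor whose
expectation is
\[ 1+\delta\big(\Gamma(\sigma)+\Gamma(\sigma')-\Gamma(\sigma\cup\sigma')
-\iota_\sigma-\iota_{\sigma'}\big)+o(\delta), \]
and the other parts cannot increase it. The quantity
$\Gamma(\sigma)+\Gamma(\sigma')-\Gamma(\sigma\cup\sigma')$ is the weight of the
active edges that meet both $\sigma$ and $\sigma'$. By rule (a), it is at most
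$\sum_{v\in S}\Gamma(\{v\})+K^2/T$. Therefore $y_\sigma y_{\sigma'}e^{-F}$ is a
supermartingale, where $F$ starts at zero and changes in each step by
\[ \delta\Big(\sum_{v\in S}\Gamma(\{v\})+\frac{K^2+1}{T}
-\iota_\sigma-\iota_{\sigma'}\Big). \]

We bound $F$ at times when $y_\sigma y_{\sigma'}>0$. Let $t\le\log(1/\rho)$ be
$\delta$ times the number of steps taken in the second phase. By rule (b), and
because $\Gamma(\{v\})\le1$, a vertex $v\in S$ has $H_v\le\log(9/s)$ if it is
loose and $H_v\le\log(9/s)+t$ if it is tight. If $t>0$ then, by rule (c), both
edges are late. Thus
\[ F\le|S|\log(9/s)+(\ell(S)-2)t+K^2+1 . \]
By optional stopping, at any stopping time we have
\[ \E\,y_\sigma y_{\sigma'}=O\Big(x^0_\sigma x^0_{\sigma'}\,s^{-|S|}
\big(1+\rho^{2-\ell(S)}\one[\sigma,\sigma'\text{ late}]\big)\Big). \]
Now $x(uv)^2\le4\sum_{\sigma,\sigma'\supseteq\{u,v\}}y_\sigma y_{\sigma'}$. Sum
over $u$ and $v$, and group the pairs $(\sigma,\sigma')$ by their intersection.
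\end{proof}

In particular $\E\Phi=O(\Theta)$ at the start of each step. There are $T/\delta$
steps, so Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:total}
\E\sum_{\text{steps}}\mc E=O(T\Theta)+o(1).
\end{equation}
Rule (a) deletes edges on account of a given pair at most once, and when it does
so it deletes weight at most $x(uv)\le Tx(uv)^2$. By Lemma~\ref{lem:pairs}, the
expected total weight deleted by rule (a) is $O(T\Theta)$.

\subsection{Edge weights}

Let $P$ be the $\ell^1$-distance between $x^*$ and the vector of weights after the
repair, where in the latter the chosen edge $\tau$ (if any) is given weight one.

\begin{lemma}\label{lem:repair}
We have $\E\sum_{\rm steps}P=O(T\Theta)+o(1)$.
\end{lemma}

\begin{proof}
Before the repair, the corresponding distance is at most $\mc E$. Indeed, in an
idle step the two vectors differ by $x_\sigma z_\sigma g_\sigma$ in each
coordinate. If $\tau$ is chosen, they differ by $x_\sigma g_\sigma$ when $\sigma$
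meets $\tau$ and agree otherwise.

Let $c^-$ be the total amount by which the repair raises negative weights to zero.
Let $c^+$ be the total amount by which it lowers edge weights to $2y_\sigma$.
After these moves, the totals at the vertices differ from one by at most
$K(\mc E+c^-+c^+)$ in sum. It follows that $P=O(\mc E+c^-+c^+)$. By (\ref{eq:g}),
\[ c^-\le2\sum_\sigma x_\sigma(g_\sigma-1)_+\le2\|g\|^2\le2\mc E . \]

To bound $c^+$, let $\psi(h)=(h-1)_+^2$ and $h_\sigma=x_\sigma/y_\sigma$, and
measure how far the weights have entered their critical intervals by
\[ \Psi=\sum_{\sigma:\,y_\sigma>0}y_\sigma\,\psi(h_\sigma). \]
Initially $\Psi=0$. Parts 1 and 2 of a step multiply $y_\sigma$ by a factor
$\chi_\sigma\in[0,2]$, and multiply $h_\sigma$ by $1-g_\sigma$ when
$\chi_\sigma>0$. Here $\E\chi_\sigma=1-\delta\iota_\sigma\le1$ and
$x_\sigma|\chi_\sigma-1|\le\nu_\sigma$. Since $\E g_\sigma=0$, we have
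$\E[\chi_\sigma g_\sigma]=\E[(\chi_\sigma-1)g_\sigma]$. We also have
\[ \psi(h(1-g))\le\psi(h)-h\psi'(h)g+h^2g^2 , \]
and $h_\sigma\le2$ and $\psi'(h_\sigma)\le2$ at the start of the step. So the
expected increase in $\Psi$ during parts 1 and 2 is at most
\[ 2\,\E\sum_\sigma\nu_\sigma|g_\sigma|+4\,\E\|g\|^2\le6\,\E\,\mc E . \]
Lowering weights to $2y_\sigma$ decreases $\Psi$ by at least $2c^+$, because
$\psi'\ge2$ on $[2,\infty)$. No other operation increases $\Psi$. As $\Psi\ge0$,
we conclude that $\E\sum c^+\le3\,\E\sum\mc E$. Now apply (\ref{eq:total}).
\end{proof}

\subsection{Vertex exposures}

\begin{lemma}\label{lem:exposure}
The expected number of vertices at which rule {\rm(b)} deletes an edge is
$O(s^{-2}T\Theta)+o(1)$.
\end{lemma}

\begin{proof}
For a vertex $v$, let $\mc S_v$ consist of the loop at $v$ together with, if $v$
is tight, the late edges at $v$. Let $s_v$ be the total weight of $\mc S_v$. By
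(A), initially $s_v\ge s$. No member of $\mc S_v$ is active while $v$ is guarded.
Deleting an edge never decreases $s_v$, since the weight passes to the loop.

Write $z_v$ for the value of $z$ at the loop, and let $w_v$ be the product of the
factors $1+z_v$ over the steps so far. At most $N$ steps are not idle. So, as long
as $v$ is unsaturated, we have $w_v\ge1$ and $w_v\ge\exp(H_v-o(1))$. In a step
that begins with $v$ unsaturated and guarded, put
\[ \zeta_v=\sum_{\sigma\in\mc S_v}x_\sigma(z_\sigma-z_v-g_\sigma). \]
Then $\E\zeta_v=0$, and $\sum_{\sigma\in\mc S_v}x^*_\sigma=s_v(1+z_v)+\zeta_v$. In
an idle step $\sum_v\zeta_v^2=o(\delta)$. If $\tau$ is chosen then, with
$\beta=-Bz$ as before,
\[ |\zeta_v|\le\beta_v+\sum_{\sigma\ni v}x_\sigma|g_\sigma| . \]
Since $\beta=-Bg$, Lemma~\ref{lem:alg} and (\ref{eq:g}) give
$\sum_v\zeta_v^2\le4K\|g\|^2\le4K\mc E$.

Let $X_v$ be the running sum of $\zeta_v/w_v$ over these steps, with $w_v$
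evaluated at the start of each step. This is a martingale, and by
(\ref{eq:total}) its final values satisfy
\[ \sum_v\E X_v^2=O(T\Theta)+o(1). \]
Let $P_v$ be the contribution to $P$ of the edges and the loop at $v$, so that
$\sum_vP_v\le KP$. In a step that leaves $v$ unsaturated, the new value of $s_v$
is at least $s_v(1+z_v)+\zeta_v-P_v$. In such a step either $z_v=0$, or the step
is idle and $z_v\zeta_v=o(\delta)$. Dividing by the new value of $w_v$ and summing
over steps, we find that while $v$ is unsaturated and guarded,
\[ \frac{s_v}{w_v}\ge s+X_v-\sum_{\text{steps}}P_v-o(1). \]
If rule (b) deletes an edge at $v$, then $w_v\ge4/s$ and $s_v\le1$, so the left
side is at most $s/4$. Hence either $X_v\le-s/4$ at that time, or
$\sum P_v\ge s/4$. Kolmogorov's maximal inequality bounds the expected number of
vertices of the first kind. Markov's inequality and Lemma~\ref{lem:repair} bound
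the expected number of the second kind.
\end{proof}

\subsection{The final matching}

Rule (b) deletes weight at most one on account of each vertex. The trajectory of
an active edge is multiplied by at most $1-\delta$ in expectation at each step,
and that of an inactive edge by at most $1$. So the expected weight deleted by
rule (c) is at most $2(1-\delta)^n\sum_\sigma x^0_\sigma\le2\rho N$.

Consider the vector with coordinates $x_\sigma+\one[\sigma\in\mc M]$, indexed by
the edges. It starts at $x^0$ and ends at the indicator vector of $\mc M$. Since
$\E x^*=x$, one step changes its expectation, in the $\ell^1$ norm, by at most the
expected value of $P$ plus the expected weight pruned. Summing over all steps and
using Lemmas~\ref{lem:repair} and~\ref{lem:exposure} and the bounds for rules (a)
and (c), we obtain Theorem~\ref{thm:process}. \qed

\section{Augmenting Trees}\label{sec:trees}

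We now prove Theorem~\ref{thm:main}. Put $\mu=L/D$, and give each edge $e$ of
$\mc H$ the weight $p_e=1/D$. Then $p(v)=1$, $p(uv)\le\mu$ and $p_e\le\mu$. Fix a
small $\varepsilon>0$ and an integer $j\ge1$ with
$\theta_j\ge\theta-\varepsilon$. Set
\[
\gamma=\mu^{\varepsilon/(2rj)},\qquad
J=\lceil2rj/\varepsilon\rceil,\qquad
s=\mu^{\varepsilon/(2(r-1))},\qquad
\rho=\mu^{(1-\varepsilon)\theta_j},\qquad
\eta=1-\frac1{4r}.
\]
Implied constants may now depend on $r$ and $\varepsilon$, and we may assume that
$\mu$ is small in terms of these. In particular $\gamma^J\le\mu$ and
$s\le\min\{(\gamma/8)^j,\,1-\eta\}$.

We will set aside a sparse matching, and then cover almost all other vertices
fractionally by trees that augment it. Small trees will be early edges and large
trees will be late edges.

\subsection{The reserve}

Mark each edge $e$ independently with probability $\gamma p_e$. The
\emph{reserve} $\mc R$ is the matching formed by the marked edges that meet no
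other marked edge. Let $Q$ be the set of vertices that it saturates, and call the
other vertices \emph{free}. A \emph{node} is either a free vertex (viewed as a
singleton) or an edge of $\mc R$, so the nodes partition the vertex set. Put
$b_v=1$ if $v$ is free and $b_v=\eta$ if $v\in Q$.

Given edge weights $q$, call a vertex $u$ \emph{poor} if the edges at $u$ that
contain a vertex of $Q\setminus\{u\}$ have total $q$-weight less than $\gamma/8$.

\begin{lemma}\label{lem:reserve}
There are weights $0\le q_e\le2p_e$, depending on $\mc R$, such that
$q(v)\le b_v$ for all $v$, and $q_e=0$ whenever $e$ contains two vertices of one
node. They satisfy
\[ \E\sum_v\big(b_v-q(v)\big)=O(\mu N), \]
and the expected number of poor vertices is $O(\mu N/\gamma)$.
\end{lemma}

\begin{proof}
The edges meeting a given edge have total $p$-weight $r+O(\mu)$. Hence
$\Pr(e\in\mc R)=(1+O(\mu))\gamma_0p_e$, where $\gamma_0=\gamma e^{-r\gamma}$.
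Marking one more edge $e'$ can add $e'$ to $\mc R$, and can remove at most $r$
edges, each of which is marked and meets $e'$. So for any real numbers $a_e$ the
Efron--Stein inequality gives
\begin{equation}\label{eq:var}
\Var\sum_{e\in\mc R}a_e
\le(r+1)\sum_{e'}\gamma p_{e'}\Big(a_{e'}^2+\sum_{e\cap e'\ne\emptyset}
\gamma p_ea_e^2\Big)
=O\Big(\gamma\sum_ep_ea_e^2\Big).
\end{equation}

Define $B$, $\Pi$ and $Z$ for the weights $p$, as in Lemma~\ref{lem:alg}. Then
$\tr Z^2\le r\mu N$. Since $B\one=\one$ and $B^*\one=r\one$, we have
$Z\one=(1-r)\one$. Let $f_e=\one[e\in\mc R]/p_e$, so that $Bf=\one_Q$, and put
$\xi=Z(f-\gamma_0\one)$. By (\ref{eq:var}), the covariance operator of $f$ has
norm $O(\gamma)$. Also $\|\E f-\gamma_0\one\|^2=O(\mu^2N)$. Therefore
\[ \E\|\xi\|^2=O(\gamma\tr Z^2+\mu^2N)=O(\mu N). \]

Define
\[ q^*_e=p_e\big(1-(1-\eta)(\Pi f)_e\big),\qquad\text{where}\qquad
(\Pi f)_e=|e\cap Q|-(r-1)\gamma_0+\xi_e . \]
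As $B\Pi f=\one_Q$, we have $q^*(v)=b_v$ for every $v$. If $|\xi_e|\le1$ then
$q^*_e\in[p_e/2,2p_e]$. Let $\hat q_e$ be the point of this interval nearest to
$q^*_e$. Then $|\hat q_e-q^*_e|\le p_e\xi_e^2$, so
$\|\hat q-q^*\|_1\le\|\xi\|^2$. To obtain $q$ from $\hat q$, first set to zero the
weights of the edges that contain two vertices of one node. These have total
weight $O(\mu N)$. Then scale down the weights at each vertex $v$ where the total
exceeds $b_v$. We get $\E\|q-\hat q\|_1=O(\mu N)$, and all the claims except the
last follow.

For a vertex $u$ let $Y_u=\frac1{r-1}\sum_{v\in Q\setminus\{u\}}p(uv)$. This is a
lower bound on the $p$-weight of the edges at $u$ that contain a vertex of
$Q\setminus\{u\}$. We can write $Y_u=\sum_{e\in\mc R}a_e$ with $0\le a_e\le2\mu$
and $\sum_ep_ea_e=1$. So $\E Y_u=(1+O(\mu))\gamma_0$, and
$\Var Y_u=O(\gamma\mu)$ by (\ref{eq:var}). Chebyshev's inequality gives
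$\Pr(Y_u<\gamma/2)=O(\mu/\gamma)$. If $Y_u\ge\gamma/2$ and $u$ is poor, then
$\hat q(u)-q(u)\ge\gamma/8$. The expected number of such $u$ is $O(\mu N/\gamma)$.
\end{proof}

\subsection{Weights of trees}

An \emph{augmenting tree} is a set $\sigma$ of pairwise disjoint edges of positive
$q$-weight, whose union is a union of nodes, such that the incidence graph between
these edges and these nodes is a tree. Its \emph{order} $t$ is the number of its
nodes that belong to $\mc R$. Counting incidences shows that it has $(r-1)t+1$
edges and $r(r-2)t+r$ free vertices.

Let $\mc G$ be the hypergraph whose vertices are the nodes, with one edge for each
augmenting tree of order at most $J$, namely the set of nodes of that tree. Its
edges have bounded size. Free vertices are tight and reserve edges are loose.
Trees of order less than $j$ are early, and the others are late.

Given a matching of $\mc G$, we can replace the reserve edges used by its trees
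with the edges of those trees, and keep the rest of $\mc R$. The result is a
matching of $\mc H$. Its unsaturated vertices are exactly the free vertices that
lie in none of the trees.

\begin{lemma}\label{lem:weights}
For some outcome of $\mc R$ there is a fractional matching $x^0$ of $\mc G$ that
satisfies {\rm(A)} and
\[ x^0_\sigma=O\Big(\prod_{e\in\sigma}p_e\Big)\ \text{ for all }\sigma,
\qquad \sum_{v\ \rm free}\big(1-x^0(v)\big)=O(\mu N/\gamma). \]
\end{lemma}

\begin{proof}
Give a tree $\sigma$ of order $t$ the weight
$x_\sigma=\eta^{-(r-1)t}\prod_{e\in\sigma}q_e$. We interpret these weights through
a random exploration from a free vertex $v$. At the start only the node $\{v\}$
has been seen, and a queue holds $v$. While the queue is nonempty, remove its
first vertex $u$ and choose an edge $e\ni u$ with probability $q_e/b_u$. The nodes
that $e$ meets are now seen. For each newly seen reserve edge, its $r-1$ vertices
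outside $e$ join the queue. We abort if
\begin{itemize}
\item[(i)] no edge is chosen, which happens with probability $1-q(u)/b_u$;
\item[(ii)] $e$ meets a previously seen node other than the node of $u$; or
\item[(iii)] more than $J$ reserve edges have been seen.
\end{itemize}
The exploration takes $O(1)$ steps. If it does not abort, then it produces a tree
containing $v$, and each such tree $\sigma$ arises with probability $x_\sigma$. So
$1-x(v)$ is the probability of aborting. If we start instead from a reserve edge,
with all $r$ of its vertices in the queue, then each tree $\sigma$ containing that
node arises with probability $x_\sigma/\eta$. So the weight at a loose vertex of
$\mc G$ is at most $\eta\le1-s$.

For any fixed vertex $u$ we claim that
\begin{equation}\label{eq:visits}
\sum_{v\ \rm free}\Pr(u\text{ enters the queue in the exploration from }v)=O(1).
\end{equation}
If $u$ enters the queue, there is a sequence $v=u_0,e_0,u_1,e_1,\dots,u_h=u$ of
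bounded length in which $e_i$ is chosen for $u_i$ and meets the node of $u_{i+1}$.
Such a sequence occurs with probability at most $\prod_i4p_{e_i}$. Summing
backward from $u$ proves (\ref{eq:visits}), since the edges meeting a node have
total $p$-weight at most $r$.

We now sum the probabilities of aborting over $v$, and take expectations over
$\mc R$. By (\ref{eq:visits}) and Lemma~\ref{lem:reserve}, cause (i) contributes
$O(\mu N)$. Cause (ii) has probability $O(\mu)$ at each step, so it also
contributes $O(\mu N)$.

For cause (iii), record the chosen edges together with the first $J+1$ reserve
edges seen, in order of appearance. Any $J+1$ distinct edges $m$ all belong to
$\mc R$ with probability at most $\prod_m\gamma p_m$. Given $\mc R$, each chosen
edge $e$ has conditional probability at most $4p_e$. The first edge of a record
contains $v$, and each later edge meets an earlier one. Summing over the possible
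records therefore gives $O(\gamma^{J+1})=O(\mu)$ for each $v$. In total,
\[ \E\sum_{v\ \rm free}(1-x(v))=O(\mu N). \]

It remains to arrange (A) at the tight vertices. When a vertex that is not poor
leaves the queue, then with probability at least $\gamma/8$ we either abort or see
a new reserve edge, and a new reserve edge refills the queue. So with probability
at least $(\gamma/8)^j\ge s$, the exploration aborts, or sees at least $j$ reserve
edges, or puts a poor vertex in the queue. In the first two cases it does not
produce an early tree. Hence the early trees at $v$ have total weight at most
\[ 1-s+\Pr(\text{a poor vertex enters the queue in the exploration from }v). \]
At each $v$ in turn, scale down the early weights if necessary so that their total
is at most $1-s$, and call the result $x^0$. By (\ref{eq:visits}), the weight
removed is at most a constant times the number of poor vertices, which has
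expectation $O(\mu N/\gamma)$. Now fix an outcome of $\mc R$ for which
$\sum_{v\ \rm free}(1-x^0(v))$ is at most its expectation.
\end{proof}

\subsection{Degrees of sets of nodes}

\begin{lemma}\label{lem:overlap}
If $S$ is a set of at least two nodes, of which $\ell$ are free vertices, then
\[ x^0(S)=O\big(\mu^{\max\{1,\,(|S|-1)/(r-1)\}}\big)
\qquad\text{and}\qquad
x^0_{\late}(S)=O\big(\mu^{\theta_j(\ell-1)}\big). \]
\end{lemma}

\begin{proof}
There are $O(1)$ choices for the shape of a tree (that is, its abstract incidence
graph) and for the positions of the members of $S$ in it. Fix these, and call
those positions \emph{known}. We sum $\prod_ep_e$ over the trees of this shape by
exposing their edges one at a time. We always expose an edge that has a known
node, after which all of its nodes are known. Each edge contributes a factor
$O(1)$ to the sum. If it has at least two known nodes when it is exposed, then it
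contributes a factor $O(\mu)$, and we call it \emph{forced}. It suffices to find
an order of exposure with enough forced edges.

A tree with $i$ edges has $1+(r-1)i$ nodes. If $k_e$ is the number of known nodes
of $e$ when it is exposed, it follows that $\sum_e(k_e-1)=|S|-1$. So in any order
at least $\lceil(|S|-1)/(r-1)\rceil$ edges are forced. This proves the first
bound.

The second bound is trivial for $\ell\le1$. For $\ell\ge2$ we may assume that $S$
consists of its $\ell$ free vertices, and that the shape has order $t\ge j$. First
expose forced edges for as long as there are any. If this exposes the whole tree,
then by (\ref{eq:theta}) the number of forced edges is
\[ (r-1)t+1=\theta_t\big(r(r-2)t+r-1\big)\ge\theta_j(\ell-1). \]

Otherwise the known nodes and the exposed edges form $c\ge1$ components, each a
proper subtree. We claim that a component with $i'$ edges has at most
$1+i'/\theta$ free vertices. This is clear if $i'=0$. If $i'\ge1$, let $t'$ be the
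number of reserve edges among its nodes. There are $i'+t'-1$ incidences between
these and the $i'$ exposed edges. One of these reserve edges meets an unexposed
edge, so $i'+t'-1\le rt'-1$, which gives $t'\ge i'/(r-1)$. The number of free
vertices in the component is therefore
\[ ri'-(i'+t'-1)\le\Big(r-1-\frac1{r-1}\Big)i'+1=1+\frac{i'}\theta , \]
as claimed.

Now grow one component, repeatedly exposing an edge attached to it and absorbing
any other component that this edge touches. No such edge touches two other
components, or it would have been exposed in the first stage. So the other
components are absorbed through $c-1$ distinct edges, all of them forced. If
$i_0$ edges were exposed in the first stage, then there are $i_0+c-1$ forced edges
in all. By the claim, and since $\theta\le1$,
\[ \ell-1\le c-1+\frac{i_0}\theta\le\frac{i_0+c-1}\theta . \]
So at least $\theta(\ell-1)\ge\theta_j(\ell-1)$ edges are forced.
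\end{proof}

\subsection{Number of unsaturated vertices}

For $|S|\ge2$ we have $|S|\le2(|S|-1)$, and so
$s^{-|S|}\mu^{\varepsilon(|S|-1)/(r-1)}\le1$. Taking geometric means of the bounds
in Lemma~\ref{lem:overlap}, with weights $\varepsilon$ and $1-\varepsilon$, we get
\[ s^{-|S|}x^0(S)=O(\mu^{1-\varepsilon})=O(\rho)
\qquad\text{and}\qquad
s^{-|S|}x^0_{\late}(S)=O\big(\rho^{\ell(S)-1}\big). \]
Since $\sum_Sx^0(S)=O(N)$, it follows that $\Theta=O(\rho N)$.

Apply Theorem~\ref{thm:process} to $\mc G$ and $x^0$. By
Lemma~\ref{lem:weights}, the expected number of free vertices that lie in no tree
of $\mc M$ is
\[ O\Big(\frac{\mu N}{\gamma}+s^{-2}\rho N\log\frac1\rho\Big)
=O\big(N\mu^{\theta-3\varepsilon}\big). \]
Hence some matching of $\mc H$ leaves $O(N\mu^{\theta-3\varepsilon})$ vertices
unsaturated. As $\varepsilon$ was arbitrary, this proves
Theorem~\ref{thm:main}. \qed

\end{document}
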